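\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Curl}{Curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\title[Instance optimality of AMFEMs]{Instance optimality of adaptive mixed finite element methods for every bulk parameter}
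\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the standard adaptive mixed finite element method with D\"orfler marking is instance optimal for every bulk parameter $\theta\in(0,1)$: the total error on each computed mesh does not exceed the total error on any bisection mesh with at most a fixed fraction of its elements. The result is derived from five hypotheses. The proof has two ingredients, a transfer of sparsity from the local best approximation errors to the error indicators, and a counting argument that charges each bisection of a competing mesh only a bounded number of times. We verify the hypotheses for the Raviart--Thomas and Brezzi--Douglas--Marini elements of any order for the Poisson and Stokes problems on Lipschitz polytopes in any dimension, and also for conforming Lagrange elements.
\end{abstract}

\maketitle

\section{Introduction}

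We study adaptive mixed finite element methods (AMFEMs) for the following class of problems. Let $\Omega\subset\R^d$, $d\ge2$, be a bounded connected Lipschitz polytope with a conforming simplicial triangulation $\T_0$, and let $U:=L^2(\Omega;\R^n)$. For $f\in U$, we seek $(\sigma,u)\in\Sigma\times U$ with
\begin{equation}\label{problem}
(\A\sigma,\tau)-(\ddiv\tau,u)=0\quad(\tau\in\Sigma),\qquad
(\ddiv\sigma,v)=(f,v)\quad(v\in U).
\end{equation}
The coefficient $\A$ is a symmetric positive semi-definite operator on $\R^{n\times d}$, constant on each element of $\T_0$, and $\|\tau\|_\A^2:=(\A\tau,\tau)$. The stress space $\Sigma$ consists of the fields in $H(\ddiv,\Omega;\R^{n\times d})$ that are $L^2$-orthogonal to a given space $\Sigma_c$ of constant matrices with $\A\Sigma_c=\{0\}$. We assume
\begin{equation}\label{coe}
\|\tau\|_{L^2(\Omega)}\le C\big(\|\tau\|_\A+\|\ddiv\tau\|_{H^{-1}(\Omega)}\big)\qquad\text{for all }\tau\in\Sigma .
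\end{equation}
The Poisson problem corresponds to $n=1$, $\A=I$ and $\Sigma_c=\{0\}$. The Stokes problem in pseudostress-velocity form corresponds to $n=d$, $\A\tau=\tau-\frac1d(\tr\tau)I$ and $\Sigma_c=\R I$.

Optimality theory for adaptive methods goes back to \cite{BDD,Ste07,CKNS}; see \cite{CFPP} for an axiomatic account. For AMFEMs, convergence was proved in \cite{CH}, and optimal rates in \cite{CHX,HuangXu} for the Poisson problem and in \cite{CGS} for the Stokes problem. Hu and Yu \cite{HY} treated the class \eqref{problem} in a unified way, for Raviart--Thomas and Brezzi--Douglas--Marini elements of any order on simply connected domains with $d=2,3$. Their main theorem says that if the best total error decays like $N^{-s}$ in the number $N$ of elements, then so does the error of the AMFEM, provided that the bulk parameter $\theta$ lies below a threshold. Later work covers other norms and other settings \cite{CR,HLMS,Li21}, again for algebraic rates and small $\theta$.

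These two restrictions have so far been addressed separately, and for other methods. The threshold cannot be removed on the basis of the axioms of adaptivity alone \cite{DK}, but Diening and Storn \cite{DS} recently proved optimal rates for all $\theta\in(0,1)$ for conforming elements and the Poisson problem. Instance optimality is stronger than rate optimality: it compares each computed mesh with every mesh of proportionally smaller size. Without coarsening, it was proved by Diening, Kreuzer and Stevenson \cite{DKS} for a modified maximum strategy in two dimensions, with extensions in \cite{KS,IP}. For the standard maximum strategy, Li \cite{Li26} obtained optimal rates in any dimension. To our knowledge, instance optimality has not been proved for D\"orfler marking with any value of $\theta$, nor for any loop without coarsening when $d\ge3$.

We remove both restrictions for the algorithm of \cite{HY}. Let $\mathbb T$ be the set of conforming bisection refinements of $\T_0$, and let $E(\T)^2:=\|\sigma-\sigma_\T\|_\A^2+\osc(\T)^2$ be the squared total error of the mixed method on $\T$.

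\begin{thm}\label{main}
Discretize \eqref{problem} by Raviart--Thomas or Brezzi--Douglas--Marini elements of any fixed order, and let $\theta\in(0,1)$. There is a constant $C$, depending only on $\Omega$, $\T_0$, $\A$, the element and $\theta$, such that for every $f\in U$ the meshes $\T_\ell$ of the AMFEM with D\"orfler marking satisfy
\[
E(\T_\ell)\le E(\T)\qquad\text{for all $\ell\ge0$ and all $\T\in\mathbb T$ with }\ C\,\#\T\le\#\T_\ell .
\]
The same holds for the standard adaptive method with conforming Lagrange elements.
\end{thm}

Nothing is assumed about the regularity of the solution or the topology of $\Omega$. Optimal algebraic rates, as in \cite{HY,DS}, are a special case. The excluded value $\theta=1$ marks every element with a nonzero indicator, which in general is uniform refinement. Theorem \ref{opt} shows more: the competitor may have hanging nodes and may use discontinuous elementwise best approximations. As a by-product, the linear element method with standard maximum marking analyzed in \cite{Li26}, with nodes created inside the faces of marked elements, is instance optimal in every dimension.

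The proof measures the error by subadditive local best errors, as in tree approximation \cite{BD}; the equivalence of local and global best errors is due to Veeser \cite{Vee} and, in $H(\ddiv)$, to Ern, Gudi, Smears and Vohral\'ik \cite{EGSV}. We first show that if the local errors are concentrated on few elements, then so is the estimator. This is a counterpart of the estimator concentration of \cite{DS}, where fractional Sobolev spaces and a best $n$-term estimate in $\ell^p$, $p<2$, are used for the same purpose. That paper relies on the fractional stability of the Ritz projection. We instead approximate the projection onto the discrete divergence free space by a few steps of an iteration with a fictitious space preconditioner, in the spirit of \cite{Nep,HX}. The second step is new. The local errors on $\T_j$ are concentrated on those elements that are bisected both by the competitor and by the algorithm within the next $L$ steps, where $L$ is fixed. A simplex has this property for at most $L$ values of $j$.

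We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $\Omega$, $\T_0$, $\A$ and the element, and $a\approx b$ if $a\lesssim b\lesssim a$. In Section 4 the constants may also depend on the marking parameter. The norm of $L^2(G)$ is $\|\cdot\|_G$, and $\|\cdot\|:=\|\cdot\|_\Omega$. For a vector field $w$, a vector $\nu$ and a skew-symmetric matrix field $\varphi$, identified with $(\varphi_{ij})_{i<j}$, let
\[
\curl w:=(\partial_jw_i-\partial_iw_j)_{i<j},\qquad w\wedge\nu:=(w_i\nu_j-w_j\nu_i)_{i<j},\qquad(\Curl\varphi)_i:=\textstyle\sum_j\partial_j\varphi_{ij}.
\]
Then $\ddiv\Curl\varphi=0$, and on a simplex $K$ with outer normal $\nu$,
\begin{equation}\label{ibp}
(w,\Curl\varphi)_K=-(\curl w,\varphi)_K+(w\wedge\nu,\varphi)_{\partial K}.
\end{equation}
On stresses, these operations act row by row.

Section 2 fixes the notation and states the hypotheses. Section 3 proves the concentration of the estimator, Section 4 proves convergence and instance optimality, and Section 5 verifies the hypotheses.

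\section{Notation and hypotheses}

Meshes are refined by newest vertex bisection, with $\T_0$ initialized as in \cite{Ste08} or, for an arbitrary $\T_0$, as in \cite{DGS}. The simplices that can arise form a binary forest with roots $\T_0$, and they are uniformly shape regular. If $\T_{j+1}$ is the coarsest conforming refinement of $\T_j$ in which all elements of $\M_j\subset\T_j$ are bisected, then the closure estimate \cite{BDD,Ste08,DGS} reads
\begin{equation}\label{closure}
\#\T_\ell-\#\T_0\lesssim\sum_{j<\ell}\#\M_j .
\end{equation}
A \emph{partition} $\cP$ is the result of finitely many bisections of $\T_0$, conforming or not. We denote by $\B(\cP)$ the set of simplices that were bisected to produce it, so that $\#\B(\cP)=\#\cP-\#\T_0$.

Let $\T\in\mathbb T$ and $h_K:=|K|^{1/d}$. For $K\in\T$, let $\N_1(K)$ be the set of elements that meet $K$, let $\N_{m+1}(K)$ be the set of those that meet an element of $\N_m(K)$, and put $\omega_K:=\bigcup\N_3(K)$. These patches consist of boundedly many elements of comparable size, and they have bounded overlap. For a vertex $a$, the hat function is $\lambda_a$ and its support is $\omega_a$. The jump across a face is $[\cdot]$; on $\partial\Omega$ it means the trace. For any quantity $\xi(K)$ and any set $\M$ of simplices, $\xi(\M):=(\sum_{K\in\M}\xi(K)^2)^{1/2}$.

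Fix $k\ge0$. Let $U_\T\subset U$ consist of the piecewise polynomials of degree at most $k$, and $V_\T$ of the $\R^{n\times d}$-valued piecewise polynomials of degree at most $k+1$. The $L^2$-projections onto these spaces are $Q$ and $\widehat Q$, and $f_\T:=Qf$. Let $\Sigma(K)$ consist of the matrix fields with rows in $P_k^d+xP_k$ (Raviart--Thomas) or in $P_{k+1}^d$ (Brezzi--Douglas--Marini), and let
\[
\widehat\Sigma_\T:=\{\tau\in H(\ddiv,\Omega;\R^{n\times d}):\tau|_K\in\Sigma(K)\text{ for }K\in\T\},\qquad
Z_\T:=\{\tau\in\widehat\Sigma_\T:\ddiv\tau=0\}.
\]
The discrete solution $(\sigma_\T,u_\T)$ solves \eqref{problem} in $(\widehat\Sigma_\T\cap\Sigma)\times U_\T$. The error indicators are given by
\begin{gather*}
\eta(\tau;K)^2:=h_K^2\|\curl\A\tau\|_K^2+h_K\|[\A\tau\wedge\nu]\|_{\partial K}^2,\qquad\osc(K):=h_K\|f-f_\T\|_K,\\
\mu_\T(K)^2:=\eta(\sigma_\T;K)^2+\osc(K)^2,\qquad\mu_\T:=\mu_\T(\T).
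\end{gather*}
For $d=2,3$ these are the indicators of \cite{HY}, up to an equivalent weight of the jumps; see Remark \ref{weights}.

We use the exponents
\[
p:=\frac{2d}{d+1},\qquad p':=\frac{2d}{d-1},\qquad\text{so that}\quad\frac1p-\frac12=\frac12-\frac1{p'}=\frac1{2d},
\]
and the space $X:=W^{1/2,p}(\Omega)$. Let $c_K(v)$ be the mean of $v$ over $\omega_K$ if $\omega_K\cap\partial\Omega=\emptyset$, and let $c_K(v):=0$ otherwise. Define the seminorm
\[
\delta_K(v):=h_K^{-1/2}\|v-c_K(v)\|_{L^p(\omega_K)} .
\]
H\"older's inequality and scaling give
\begin{equation}\label{delta2}
\sum_{K\in\T}\delta_K(v)^2\lesssim\|v\|^2\quad(v\in L^2),\qquad\delta_K(w)\approx\|w-c_K(w)\|_{\omega_K}\quad(w\in V_\T).
\end{equation}

The hypotheses below refer only to $\sigma\in L^2$, $\sigma_\T\in V_\T$, the subspaces $Z_\T\subset V_\T$, the indicators and the oscillation. They therefore make sense for conforming methods as well. Each is required for all $\T\in\mathbb T$.

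\begin{hypothesis}\label{H1}
There are local errors $e(K)\ge0$, defined on the whole forest, such that $e(K_1)^2+e(K_2)^2\le e(K)^2$ for the children $K_1,K_2$ of $K$, and $e(\T)\lesssim E(\T)\lesssim\mu_\T$.
\end{hypothesis}

\begin{hypothesis}\label{H2}
We have $Z_{\T_0}\subset Z_\T$ and $(\A(\sigma-\sigma_\T),z)=0$ for all $z\in Z_\T$. For each $z\in Z_\T$ there is $z'\in Z_\T$ with $\A z'=\A z$ and $\|z'\|\lesssim\|z\|_\A$.
\end{hypothesis}

\begin{hypothesis}\label{H3}
There is $\tau_\T\in\sigma_\T+Z_\T$ such that, for all $K\in\T$,
\[
\|\sigma-\tau_\T\|_K\lesssim e(\N_3(K)),\qquad\mu_\T(K)\lesssim e(\N_3(K))+\delta_K\big(\A(\sigma_\T-\tau_\T)\big).
\]
\end{hypothesis}

\begin{hypothesis}\label{H4}
There is a linear map $R$ from (vector-valued) $H^1(\R^d)$ to $Z_\T$ with the following properties.
\begin{enumerate}
\item[(a)] $\|R\varphi\|\lesssim\|\varphi\|_{H^1(\R^d)}$, and each $z\in Z_\T$ can be written as $z=z_0+R\varphi$ with $z_0\in Z_{\T_0}$ and $\|z_0\|+\|\varphi\|_{H^1(\R^d)}\lesssim\|z\|$.
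\item[(b)] $\|R\varphi\|_X\lesssim\|\varphi\|_{W^{3/2,p}(\R^d)}$ for $\varphi\in H^1(\R^d)\cap W^{3/2,p}(\R^d)$.
\item[(c)] $|(w,R\varphi)|\lesssim\|w\|_X\|\varphi\|_{W^{1/2,p'}(\R^d)}$ for $w\in V_\T$ and $\varphi\in C_c^\infty(\R^d)$.
\end{enumerate}
\end{hypothesis}

\begin{hypothesis}\label{H5}
There are $\rho\in(0,1)$ and $C>0$ such that, for every refinement $\T'\in\mathbb T$ of $\T$ and every $t>0$, we have $\osc(\T')\le\osc(\T)$ and
\begin{align*}
\mu_{\T'}^2&\le(1+t)\big(\mu_\T^2-\rho\,\mu_\T(\T\setminus\T')^2\big)+C(1+t^{-1})\|\sigma_{\T'}-\sigma_\T\|_\A^2,\\
\|\sigma_{\T'}-\sigma_\T\|_\A^2&\le\|\sigma-\sigma_\T\|_\A^2-\|\sigma-\sigma_{\T'}\|_\A^2+C\|\sigma-\sigma_{\T'}\|_\A\big(\osc(\T)^2-\osc(\T')^2\big)^{1/2}.
\end{align*}
\end{hypothesis}

\section{Concentration of the estimator}

In this section we assume Hypotheses \ref{H1}--\ref{H4}. We begin with some standard facts on fractional Sobolev spaces. Write
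\[
|v|_{q,G}^q:=\int_G\int_G\frac{|v(x)-v(y)|^q}{|x-y|^{d+q/2}}\,dx\,dy,\qquad\|v\|_X^p=\|v\|_{L^p(\Omega)}^p+|v|_{p,\Omega}^p .
\]
Let $G$ be a patch containing the element $K$, and let $v_G$ be the mean of $v$ over $G$. Jensen's inequality gives
\begin{equation}\label{poinc}
\|v-v_G\|_{L^q(G)}\lesssim h_K^{1/2}|v|_{q,G}\qquad(q=p,p').
\end{equation}
Since $1/2>1/p'$, the trace theorem, scaling and H\"older's inequality then give
\begin{equation}\label{trace}
h_K^{-1}\|v-v_G\|_K+h_K^{-1/2}\|v-v_G\|_{\partial K}\lesssim|v|_{p',G}.
\end{equation}
Since $1/2<1/p$, Hardy's inequality \cite[Section 1.4.4]{Gri} holds without boundary conditions. For $G=\Omega$ and, by scaling, for $G=K$, it reads
\begin{equation}\label{hardy}
\int_G|v|^p\dist(x,\partial G)^{-p/2}\,dx\lesssim|v|_{p,G}^p+(\diam G)^{-p/2}\|v\|_{L^p(G)}^p .
\end{equation}
For $x\in G$ we have $\int_{\R^d\setminus G}|x-y|^{-d-p/2}dy\lesssim\dist(x,\partial G)^{-p/2}$. Hence \eqref{hardy} shows that extension by zero is bounded from $X$ to $W^{1/2,p}(\R^d)$, and that
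\begin{equation}\label{glue}
\|v\|_X^p\lesssim\sum_{K\in\T}\big(|v|_{p,K}^p+h_K^{-p/2}\|v\|_{L^p(K)}^p\big).
\end{equation}
On $\R^d$, the spaces $W^{1/2,q}$ and $W^{-1/2,q'}$ are dual to each other, the derivatives $\partial_i$ map $W^{1/2,q}$ boundedly to $W^{-1/2,q}$, and $1-\Delta:W^{3/2,q}\to W^{-1/2,q}$ is an isomorphism, for $1<q<\infty$ \cite[Sections 2.3.8 and 2.11.2]{Tri}. In particular,
\begin{equation}\label{dual}
|(w,\partial_i\chi)|\lesssim\|w\|_X\|\chi\|_{W^{1/2,p'}(\R^d)}\qquad\big(w\in X\cap L^2,\ \chi\in H^1(\R^d)\cap W^{1/2,p'}(\R^d)\big).
\end{equation}

\begin{lem}\label{Xlem}
For $v\in X$ and $w\in V_\T$ we have $\|\A v\|_X\lesssim\|v\|_X$ and
\begin{align}
\sum_{K\in\T}\delta_K(v)^p&\lesssim\|v\|_X^p,\label{jack}\\
\|w\|_X^p&\lesssim\|v\|_X^p+\sum_{K\in\T}\|w-c_K(v)\|_K^p.\label{bern}
\end{align}
\end{lem}

\begin{proof}
The first claim is \eqref{glue} on $\T_0$. If $\omega_K\cap\partial\Omega=\emptyset$, then $\delta_K(v)\lesssim|v|_{p,\omega_K}$ by \eqref{poinc}. Otherwise $\dist(x,\partial\Omega)\lesssim h_K$ on $\omega_K$, so that $\delta_K(v)^p\lesssim\int_{\omega_K}|v|^p\dist(x,\partial\Omega)^{-p/2}dx$. Bounded overlap and \eqref{hardy} yield \eqref{jack}.

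For \eqref{bern}, apply \eqref{glue} to $w-v$, written on $K$ as $(w-c_K(v))-(v-c_K(v))$. By inverse estimates, the first part contributes at most $C\|w-c_K(v)\|_K^p$. The second contributes at most $|v|_{p,K}^p+\delta_K(v)^p$, and \eqref{jack} applies.
\end{proof}

We call $w\in Z_\T$ a \emph{Galerkin projection} of $g$ if $(\A w,z)=(\A g,z)$ for all $z\in Z_\T$. Such a $w$ exists, because it minimizes $\|g-w\|_\A$ over a finite-dimensional space, and it satisfies $\|w\|_\A\le\|g\|_\A$.

\begin{lem}\label{iter}
There are $\kappa\in(0,1)$ and $\Lambda\ge1$, independent of $\T$, with the following property. If $w$ is a Galerkin projection of $g\in V_\T$, then for every $m\ge0$ there is $w_m\in Z_\T$ with
\[
\|w-w_m\|_\A\le\kappa^m\|g\|_\A,\qquad\|\A w_m\|_X\le\Lambda^m\|g\|_X .
\]
\end{lem}

\begin{proof}
Let $P_0$ be the $L^2$-projection onto $Z_{\T_0}$. For $y\in V_\T$, define $\varphi_y\in H^1(\R^d)$ and $Sy\in Z_\T$ by
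\[
(\varphi_y,\chi)_{H^1(\R^d)}=(y,R\chi)\quad\text{for all }\chi\in H^1(\R^d),\qquad Sy:=P_0y+R\varphi_y .
\]
Then $Sy=0$ if $y\perp Z_\T$, and $(Sy,y)=\|P_0y\|^2+\|\varphi_y\|_{H^1}^2$. For $z=z_0+R\varphi$ we have $(y,z)=(P_0y,z_0)+(\varphi_y,\varphi)_{H^1}$. Hypothesis \ref{H4}(a) therefore gives
\begin{equation}\label{Sbounds}
\|Sy\|^2\lesssim(Sy,y),\qquad(y,z)\lesssim(Sy,y)^{1/2}\|z\|\quad(z\in Z_\T).
\end{equation}
By Hypothesis \ref{H4}(c), the distribution $(1-\Delta)\varphi_y$ has norm at most $C\|y\|_X$ in $W^{-1/2,p}(\R^d)$. Thus $\|\varphi_y\|_{W^{3/2,p}}\lesssim\|y\|_X$. Since $Z_{\T_0}$ is a fixed finite-dimensional space, Hypothesis \ref{H4}(b) implies
\begin{equation}\label{SX}
\|Sy\|_X\lesssim\|y\|_X .
\end{equation}

Let $z\in Z_\T$, and let $z'$ be as in Hypothesis \ref{H2}. By \eqref{Sbounds},
$\|z\|_\A^2=(\A z,z')\lesssim(S\A z,\A z)^{1/2}\|z\|_\A$, that is, $\|z\|_\A^2\lesssim(S\A z,\A z)$. Using the first bound in \eqref{Sbounds}, we can fix $t>0$ and $\kappa<1$, independent of $\T$, such that
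\[
\|z-tS\A z\|_\A^2=\|z\|_\A^2-2t(S\A z,\A z)+t^2\|S\A z\|_\A^2\le\|z\|_\A^2-t(S\A z,\A z)\le\kappa^2\|z\|_\A^2 .
\]
Set $w_0:=0$ and $w_{m+1}:=w_m+tS\A(g-w_m)$. Since $\A(g-w)\perp Z_\T$, we have $w-w_{m+1}=(1-tS\A)(w-w_m)$, which proves the first estimate. By \eqref{SX} and Lemma \ref{Xlem}, $\|\A w_{m+1}\|_X\lesssim\|\A w_m\|_X+\|g\|_X$, and the second estimate follows by induction.
\end{proof}

\begin{thm}\label{conc}
There is a constant $C_*$, and for each $\eps\in(0,1)$ a constant $C_\eps$, such that for every $\T\in\mathbb T$ and $\cR\subset\T$ there is $\D\subset\T$ with
\[
\#\D\le C_\eps\,\#\cR,\qquad\mu_\T(\T\setminus\D)\le C_*\big(e(\T\setminus\cR)+\eps\,e(\T)\big).
\]
In particular, $\mu_\T\approx e(\T)\approx E(\T)$.
\end{thm}

\begin{proof}
Let $\cR':=\{K\in\T:\N_3(K)\cap\cR\ne\emptyset\}$, so that $\#\cR'\lesssim\#\cR$. By Hypothesis \ref{H2}, $w:=\sigma_\T-\tau_\T$ is a Galerkin projection of $\sigma-\tau_\T$. Since $\A Z_\T\subset V_\T$, it is also one of $g:=\widehat Q(\sigma-\tau_\T)$. Let $g'$ equal $g$ on the elements of $\cR'$ and vanish elsewhere. By Hypothesis \ref{H3},
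\[
\|g'\|\lesssim e(\T),\qquad\|g-g'\|\lesssim e(\T\setminus\cR).
\]
By \eqref{bern} with $v=0$ and H\"older's inequality, $\|g'\|_X\lesssim(\#\cR')^{1/(2d)}e(\T)$.

Let $w'$ be a Galerkin projection of $g'$. Then $\|w-w'\|_\A\le\|g-g'\|_\A$. Choose $m$ with $\kappa^m\le\eps$, and let $w_m$ be the approximation of $w'$ from Lemma \ref{iter}. From \eqref{delta2} and \eqref{jack} we obtain
\begin{align*}
\Big(\sum_K\delta_K(\A(w-w_m))^2\Big)^{1/2}&\lesssim\|w-w_m\|_\A\lesssim e(\T\setminus\cR)+\eps\,e(\T),\\
\Big(\sum_K\delta_K(\A w_m)^p\Big)^{1/p}&\lesssim\Lambda^m(\#\cR')^{1/(2d)}e(\T).
\end{align*}
Put $M:=\lceil(\Lambda^m/\eps)^{2d}\rceil\,\#\cR'$. Let $\D$ be the union of $\cR'$ and the $M$ elements with the largest values of $\delta_K(\A w_m)$, or all of $\T$ if $M\ge\#\T$. If the $M\ge1$ largest entries of a sequence are removed, the $\ell^2$ norm of the rest is at most $M^{1/2-1/p}=M^{-1/(2d)}$ times the $\ell^p$ norm of the sequence (Stechkin's lemma). Hence
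\[
\Big(\sum_{K\notin\D}\delta_K(\A w_m)^2\Big)^{1/2}\lesssim\eps\,e(\T).
\]
This also holds if $M=0$, since then $g'=0$ and $\A w_m=0$. Summing the squares of the second bound of Hypothesis \ref{H3} over $K\notin\D$ proves the estimate. Taking $\cR=\emptyset$ gives $\mu_\T\lesssim e(\T)$, and Hypothesis \ref{H1} supplies the remaining inequalities.
\end{proof}

\section{Convergence and instance optimality of AMFEM}

We now assume Hypotheses \ref{H1}--\ref{H5}, and we replace the subscript $\T_j$ by $j$.

\medskip\noindent{\bf Algorithm.} Fix $\theta\in(0,1)$. For $j=0,1,2,\dots$:
\begin{itemize}
\item compute $\sigma_j$ on $\T_j$;
\item compute the indicators $\mu_j(K)$, $K\in\T_j$;
\item choose $\M_j\subset\T_j$ of minimal cardinality with $\mu_j(\M_j)^2\ge\theta\mu_j^2$;
\item let $\T_{j+1}$ be the coarsest conforming refinement in which all elements of $\M_j$ are bisected.
\end{itemize}
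Minimality up to a fixed factor would suffice; the factor then enters the constants.

\subsection{Convergence}
The following result is well known \cite{CKNS,CHX,CFPP,HY}. We include the short proof.

\begin{lem}\label{linear}
There is $\alpha\in(0,1)$ such that $\mu_{j+m}\lesssim\alpha^m\mu_j$ for all $j,m\ge0$.
\end{lem}

\begin{proof}
Put $d_i:=\|\sigma_{i+1}-\sigma_i\|_\A$. For small $t$, Hypothesis \ref{H5} and the marking give $\mu_{i+1}^2\le\alpha_0\mu_i^2+Cd_i^2$ with $\alpha_0:=(1+t)(1-\rho\theta)<1$. Let $s:=\sum_{i=j}^{J+1}\mu_i^2$. Summing the second inequality of Hypothesis \ref{H5}, and using $E(\T_i)\lesssim\mu_i$ and the Cauchy--Schwarz inequality, we get $\sum_{i=j}^Jd_i^2\lesssim\mu_j^2+\mu_js^{1/2}$. Hence $(1-\alpha_0)s\lesssim\mu_j^2+\mu_js^{1/2}$, and so $s\lesssim\mu_j^2$ uniformly in $J$. The tails $s_j:=\sum_{i\ge j}\mu_i^2$ thus satisfy $s_j\le C\mu_j^2=C(s_j-s_{j+1})$ with some $C>1$. It follows that $\mu_{j+m}^2\le s_{j+m}\le C(1-1/C)^m\mu_j^2$.
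\end{proof}

\subsection{Instance optimality}
The comparison lemma of \cite{Ste07}, and its extension in \cite{DS}, involve one competing mesh. Ours involves two, and counts only the elements that both of them bisect.

\begin{lem}\label{comp}
For each $\theta\in(0,1)$ there are $\eps\in(0,1)$ and $C_\theta$ with the following property. If $\T\in\mathbb T$ and the partitions $\cP,\cP'$ satisfy $\max\{e(\cP),e(\cP')\}\le\eps\,e(\T)$, then there is $\D\subset\T$ with
\[
\mu_\T(\D)^2\ge\theta\mu_\T^2,\qquad\#\D\le C_\theta\,\#\big(\T\cap\B(\cP)\cap\B(\cP')\big).
\]
\end{lem}

\begin{proof}
Each $K\in\T\setminus\B(\cP)$ is an element of $\cP$ or a descendant of one. The subadditivity in Hypothesis \ref{H1} gives $e(\T\setminus\B(\cP))\le e(\cP)$, and likewise for $\cP'$. Thus $\cR:=\T\cap\B(\cP)\cap\B(\cP')$ satisfies $e(\T\setminus\cR)\le2\eps\,e(\T)$. Theorem \ref{conc} yields $\D$ with $\#\D\le C_\eps\#\cR$ and $\mu_\T(\T\setminus\D)\le3C_*\eps\,e(\T)$. Since $e(\T)\lesssim\mu_\T$ and $C_*$ does not depend on $\eps$, we can fix $\eps$ so that the last bound is at most $(1-\theta)^{1/2}\mu_\T$.
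\end{proof}

\begin{thm}\label{opt}
For every $\theta\in(0,1)$ and $\gamma>0$ there is a constant $C$, independent of $f$, such that for every partition $\cP$ and every $\ell\ge0$,
\[
\#\T_\ell\ge C\,\#\cP\quad\Longrightarrow\quad E(\T_\ell)\le\gamma\,e(\cP).
\]
In particular, for a suitable $C$, we have $E(\T_\ell)\le E(\T)$ for all $\T\in\mathbb T$ with $C\,\#\T\le\#\T_\ell$.
\end{thm}

\begin{proof}
Take $\eps$ from Lemma \ref{comp}. By Lemma \ref{linear} and Theorem \ref{conc}, there is an integer $L\ge1$, independent of $f$, such that $e(\T_{j+L})\le\eps\,e(\T_j)$ for all $j$. Let $J$ be the first index with $\eps\,e(\T_J)\le e(\cP)$, and let $J:=\infty$ if there is none.

For $j<J$, apply Lemma \ref{comp} to $\T_j$, $\cP$ and $\cP':=\T_{j+L}$. The minimality of $\M_j$ gives
\[
\#\M_j\le C_\theta\,\#\cR_j,\qquad\cR_j:=\T_j\cap\B(\cP)\cap\B(\T_{j+L}).
\]
If $K\in\cR_j$, then $K$ is not an element of $\T_i$ for any $i\ge j+L$, and so $K\notin\cR_i$ for these $i$. Each $K\in\B(\cP)$ therefore belongs to at most $L$ of the sets $\cR_j$. Consequently,
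\begin{equation}\label{count}
\sum_{j<J}\#\M_j\le C_\theta L\,\#\B(\cP).
\end{equation}
For $j<J$ we have $e(\T_j)>0$, hence $\mu_j>0$ and $\M_j\ne\emptyset$. So $J$ is finite, and \eqref{closure} gives $\#\T_J\lesssim\#\cP$.

For $\ell\ge J$, Lemma \ref{linear} yields $E(\T_\ell)\lesssim\alpha^{\ell-J}e(\T_J)\le\alpha^{\ell-J}\eps^{-1}e(\cP)$. Thus there is $L'$, independent of $f$ and $\cP$, such that $E(\T_\ell)\le\gamma\,e(\cP)$ for all $\ell\ge J+L'$.

It remains to bound $\#\T_{J+L'}$. The sets $\M_i$, $i<j$, are disjoint subsets of $\B(\T_j)$, and $\M_j\subset\T_j$. By \eqref{closure}, $\#\T_{j+1}\le C_1\#\T_j$ with a fixed $C_1$. Hence $\#\T_{J+L'}\le C_1^{L'}\#\T_J<C\,\#\cP$ for a suitable $C$, and $\#\T_\ell\ge C\,\#\cP$ forces $\ell>J+L'$. The last assertion follows by taking $\cP=\T$ and $\gamma$ so small that $\gamma\,e(\T)\le E(\T)$.
\end{proof}

\begin{rem}\label{weights}
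The marking may use any indicators $\tilde\mu_\T(K)\approx\mu_\T(K)$, for example those of \cite{HY}, in which the jumps are weighted by the size of the face. The marked set then satisfies the bulk criterion for $\mu_\T$ with a parameter $c\theta>0$, so Lemma \ref{linear} holds. Theorem \ref{conc} holds for $\tilde\mu_\T$, and so do Lemma \ref{comp} and Theorem \ref{opt}.
\end{rem}

\subsection{Maximum marking}
The same count applies to the maximum strategy, once the steps are grouped by the size of the error as in \cite{Li26}. Let $\hat\mu_j:=\max_K\mu_j(K)$ and $\vartheta\in(0,1]$. In this subsection $\M_j$ is any nonempty set with $\mu_j(K)\ge\vartheta\hat\mu_j$ for all $K\in\M_j$. Marked elements undergo a fixed number of generations of bisection, which only changes the constant in \eqref{closure}.

\begin{thm}\label{max}
Suppose that $\inf_\cP e(\cP)=0$ and that
\begin{equation}\label{summ}
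\sum_{i\ge j}\mu_i(\M_i)^2\lesssim\mu_j^2\qquad\text{for all }j\ge0 .
\end{equation}
Then there is $C$ such that $E(\T_\ell)\le C\,e(\cP)$ for every partition $\cP$ with $C\,\#\cP\le\#\T_\ell$.
\end{thm}

\begin{proof}
The sequence $e_j:=e(\T_j)$ is nonincreasing. Lemma \ref{comp} with $\theta=1/2$ provides $\eps$ such that
\begin{equation}\label{maxlow}
e_j^2\lesssim\hat\mu_j^2\,\#\big(\T_j\cap\B(\cP)\cap\B(\cP')\big)\qquad\text{if }\max\{e(\cP),e(\cP')\}\le\eps e_j .
\end{equation}
By \eqref{summ}, $\hat\mu_j\to0$. If $\lim e_j$ were positive, \eqref{maxlow} with a fixed $\cP=\cP'$ of small error would give a contradiction. So $e_j\to0$.

Now fix $\cP$, and define $J$ as in the proof of Theorem \ref{opt}. Let $j_i$ be the first index $j$ with $e_j\le\eps^ie_0$, and let $n_i:=\#\big(\B(\cP)\cap\B(\T_{j_{i+2}})\setminus\B(\T_{j_i})\big)$. Then $\sum_in_i\le2\,\#\B(\cP)$. Each $j<J$ lies in a block $j_i\le j<j_{i+1}$, where $e_j>\eps^{i+1}e_0$. There \eqref{maxlow} applies with $\cP'=\T_{j_{i+2}}$ and gives
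\[
\#\M_j\le\frac{\mu_j(\M_j)^2}{\vartheta^2\hat\mu_j^2}\lesssim n_i\,\frac{\mu_j(\M_j)^2}{\eps^{2i}e_0^2}.
\]
By \eqref{summ} and $\mu_{j_i}\lesssim\eps^ie_0$, the sum over the block is at most $Cn_i$. Hence $\sum_{j<J}\#\M_j\lesssim\#\B(\cP)$, so $J<\infty$ and $\#\T_J\lesssim\#\cP$. For $\ell\ge J$ we have $E(\T_\ell)\lesssim e_J\le\eps^{-1}e(\cP)$.
\end{proof}

\section{Applications}

We now verify the five hypotheses. Together with Theorem \ref{opt}, Theorems \ref{mixed} and \ref{conf} below prove Theorem \ref{main}.

\subsection{The mixed Poisson and Stokes problems}
We treat all problems \eqref{problem} that satisfy \eqref{coe} at once. For the Poisson problem, \eqref{coe} is trivial. For the Stokes problem, $q:=\frac1d\tr\tau$ has mean zero and $\nabla q=\ddiv\tau-\ddiv\A\tau$, so \eqref{coe} follows from Ne\v cas' inequality $\|q\|\lesssim\|\nabla q\|_{H^{-1}(\Omega)}$.

For $\tau\in H(\ddiv,\Omega;\R^{n\times d})$, define
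\[
e_\tau(K)^2:=\min_{\chi\in\Sigma(K)}\|\tau-\chi\|_K^2+h_K^2\min_{v\in P_k^n}\|\ddiv\tau-v\|_K^2,\qquad e:=e_\sigma .
\]
The following projection is a variant of the one in \cite{EGSV}. We give the construction because we need both families of elements and all dimensions.

\begin{lem}\label{Pi}
There is a linear projection $\Pi=\Pi_\T$ from $H(\ddiv,\Omega;\R^{n\times d})$ onto $\widehat\Sigma_\T$ with $\ddiv\Pi\tau=Q\ddiv\tau$, such that $\Pi\tau|_K$ depends only on $\tau$ on $\bigcup\N_2(K)$, and
\begin{align}
\|\tau-\Pi\tau\|_K&\lesssim e_\tau(\N_2(K)),\label{Pi1}\\
\|\Pi\tau\|_K&\lesssim\|\widehat Q\tau\|_{\bigcup\N_2(K)}\qquad\text{if }\ddiv\tau=0.\label{Pi2}
\end{align}
\end{lem}

\begin{proof}
Let $\tau^\circ|_K$ be the $L^2$-projection of $\tau$ onto $\Sigma(K)$. Testing with element and face bubbles \cite{Ver} gives $h_K\|\ddiv(\tau-\tau^\circ)\|_K\lesssim e_\tau(K)$, and $h_K^{1/2}\|[\tau^\circ\nu]\|_F\lesssim e_\tau(K)+e_\tau(K')$ on each interior face $F=K\cap K'$. Define $\tau'\in\widehat\Sigma_\T$ by averaging the two values of each normal degree of freedom of $\tau^\circ$ on interior faces, keeping all other degrees of freedom. Then
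\begin{equation}\label{avg}
\|\tau-\tau'\|_K+h_K\|\ddiv(\tau-\tau')\|_K\lesssim e_\tau(\N_1(K)).
\end{equation}

For each vertex $a$, let $g_a:=Q\ddiv(\lambda_a(\tau-\tau'))$. This function is supported in $\omega_a$, it has mean zero if $a\notin\partial\Omega$, and $\sum_ag_a=Q\ddiv\tau-\ddiv\tau'$. We claim that some $\zeta_a\in\widehat\Sigma_\T$ supported in $\omega_a$ satisfies $\ddiv\zeta_a=g_a$ and $\|\zeta_a\|\lesssim\diam(\omega_a)\|g_a\|$. Since $\Omega$ is Lipschitz, the elements of $\omega_a$ are connected through faces containing $a$, and one such face lies on $\partial\Omega$ if $a\in\partial\Omega$. A combination of the lowest-order Raviart--Thomas basis functions of these faces therefore matches the element means of $g_a$. On each element, the remainder has mean zero and is the divergence of a field in $\Sigma(K)$ with zero normal trace. The bound follows by scaling.

Take $\zeta_a$ of minimal norm, so that it depends linearly on $\tau$, and set $\Pi\tau:=\tau'+\sum_a\zeta_a$. If $\tau\in\widehat\Sigma_\T$, then $\tau'=\tau$ and $g_a=0$. Commutativity and locality hold by construction, and \eqref{Pi1} follows from \eqref{avg}. Finally, $\tau'$ depends only on $\widehat Q\tau$, and if $\ddiv\tau=0$, then $g_a=Q\big((\widehat Q\tau-\tau')\nabla\lambda_a-\lambda_a\ddiv\tau'\big)$. Inverse estimates give \eqref{Pi2}.
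\end{proof}

The next lemma is the classical construction of a vector potential \cite[Section I.3]{GR}, preceded by a correction of the boundary fluxes.

\begin{lem}\label{pot}
Every divergence free $z\in L^2(\Omega;\R^{n\times d})$ can be written on $\Omega$ as $z=z_0+\Curl\varphi$, with $z_0\in Z_{\T_0}$, $\varphi\in H^1(\R^d)$ and $\|z_0\|+\|\varphi\|_{H^1(\R^d)}\lesssim\|z\|$.
\end{lem}

\begin{proof}
We may take $n=1$. Let $B\supset\overline\Omega$ be an open ball, let $G_1,\dots,G_r$ be the components of $B\setminus\overline\Omega$, and put $\Gamma_i:=\partial G_i\cap\partial\Omega$. The fluxes of $z$ through the $\Gamma_i$ are bounded by $C\|z\|$ and sum to zero. For $i>1$, join a face of $\Gamma_1$ to a face of $\Gamma_i$ by a chain of elements of $\T_0$. A unit flux along this chain defines a divergence free lowest-order Raviart--Thomas field. A combination $z_0$ of these fields has the same fluxes as $z$.

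By solving a Neumann problem in each $G_i$, we extend $z-z_0$ to a divergence free $\hat z\in L^2(\R^d)$ supported in $\overline B$, with $\|\hat z\|_{\R^d}\lesssim\|z\|$. The Newtonian potentials $\varphi_{ij}:=\Delta^{-1}(\partial_j\hat z_i-\partial_i\hat z_j)$ satisfy $\Curl\varphi=\hat z$ and $\|\varphi\|_{H^1(B)}\lesssim\|z\|$. Multiplication by a cutoff function that equals one on $\Omega$ completes the proof.
\end{proof}

\begin{thm}\label{mixed}
The Raviart--Thomas and Brezzi--Douglas--Marini discretizations of \eqref{problem} satisfy Hypotheses \ref{H1}--\ref{H5}.
\end{thm}

\begin{proof}
We start with three observations. First, the first equation of \eqref{problem} holds trivially for $\tau\in\Sigma_c$. It therefore holds for all $\tau\in H(\ddiv)$, and its discrete version holds for all $\tau\in\widehat\Sigma_\T$. In particular, $\A\sigma$ is orthogonal to all divergence free fields, and $\A\sigma_\T\perp Z_\T$.

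Second, if $g\in U$ has mean zero on each $K\in\T$, then $\|g\|_{H^{-1}(\Omega)}\lesssim\|h_\T g\|$ by Poincar\'e's inequality, where $h_\T|_K:=h_K$. Solving a Dirichlet problem for the Laplacian gives a field $\zeta$ with
\begin{equation}\label{lift}
\ddiv\zeta=g,\qquad\|\zeta\|\lesssim\|h_\T g\| .
\end{equation}

Third, let $\varphi_a$ be the mean of $\varphi\in H^1(\R^d)$ over $\omega_a$. The field $\Curl(\lambda_a\varphi_a)$ is piecewise constant and divergence free, so it lies in $Z_\T$. Hence
\begin{equation}\label{pu}
\Curl\varphi-\sum_a\Curl\psi_a\in Z_\T,\qquad\psi_a:=\lambda_a(\varphi-\varphi_a).
\end{equation}

\emph{Hypothesis \ref{H1}.} Subadditivity holds because the polynomial spaces do not depend on $K$ and $h_K$ decreases under bisection. By \eqref{coe} and $\ddiv(\sigma-\sigma_\T)=f-f_\T$, we have $\|\sigma-\sigma_\T\|\lesssim E(\T)$, and so $e(\T)\lesssim E(\T)$.

For reliability, take $\zeta$ from \eqref{lift} with $g=f-f_\T$. Then $z:=\sigma-\sigma_\T-\zeta$ is divergence free and $\|z\|\lesssim E(\T)$. By Lemma \ref{pot}, \eqref{pu}, \eqref{ibp}, and the Poincar\'e and trace inequalities on $\omega_a$,
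\[
(\A(\sigma-\sigma_\T),z)=-\sum_a(\A\sigma_\T,\Curl\psi_a)\lesssim\mu_\T\|\nabla\varphi\|\lesssim\mu_\T E(\T).
\]
Since also $(\A(\sigma-\sigma_\T),\zeta)\lesssim E(\T)\osc(\T)$, we get $E(\T)^2\lesssim\mu_\T E(\T)$.

\emph{Hypothesis \ref{H2}.} The spaces are nested, and the orthogonality was noted above. Let $z'$ be $z$ minus its $L^2$-projection onto $\Sigma_c$, and apply \eqref{coe}.

\emph{Hypothesis \ref{H3}.} Let $\tau_\T:=\Pi\sigma$. Then $\ddiv\tau_\T=f_\T=\ddiv\sigma_\T$, and \eqref{Pi1} gives the first bound. We have $(\A\sigma,\Curl\psi)=0$ for all $\psi\in H^1(\Omega)$. Testing \eqref{ibp} with element and face bubbles \cite{Ver} thus gives
\[
\eta(\tau_\T;K)\lesssim\|\sigma-\tau_\T\|_{\bigcup\N_1(K)}\lesssim e(\N_3(K)).
\]
For $w\in V_\T$, the value $\eta(w;K)$ is unchanged if $c_K(\A w)$ is subtracted from $\A w$, because this constant is zero when $K$ has a boundary face. Inverse estimates and \eqref{delta2} give $\eta(w;K)\lesssim\delta_K(\A w)$. The second bound follows from the triangle inequality and $\osc(K)\le e(K)$.

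\emph{Hypothesis \ref{H4}.} Let $R\varphi:=\Pi(\Curl\varphi|_\Omega)\in Z_\T$. Property (a) follows from \eqref{Pi2} and Lemma \ref{pot}, since $\Pi$ is the identity on $Z_\T$.

For (b), let $v:=\Curl\varphi|_\Omega$. As $\Pi$ reproduces constants, \eqref{Pi2} and the local $L^p$-stability of $\widehat Q$ give
\[
\|\Pi v-c_K(v)\|_K\lesssim\|\widehat Q(v-c_K(v))\|_{\omega_K}\lesssim\delta_K(v).
\]
By \eqref{bern} and \eqref{jack}, $\|\Pi v\|_X\lesssim\|v\|_X\lesssim\|\varphi\|_{W^{3/2,p}(\R^d)}$.

For (c), we use \eqref{pu} to write
\[
R\varphi=\Curl\varphi+\sum_ay_a,\qquad y_a:=(\Pi-1)\Curl\psi_a .
\]
The term $(w,\Curl\varphi)$ is bounded by \eqref{dual}. For each $a$, choose an element $K_a$ containing $a$. The field $y_a$ is divergence free and supported in $\omega_{K_a}$. If $\omega_{K_a}\cap\partial\Omega=\emptyset$, it has compact support in $\Omega$ and therefore has mean zero. In either case, \eqref{delta2} and \eqref{Pi2} give
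\[
|(w,y_a)|=|(w-c_{K_a}(w),\widehat Qy_a)|\lesssim\delta_{K_a}(w)\,\|\widehat Q\Curl\psi_a\| .
\]
On each element $K\subset\omega_a$, testing with polynomials in \eqref{ibp} and using \eqref{trace} yields
\[
\|\widehat Q\Curl\psi_a\|_K\lesssim h_K^{-1}\|\psi_a\|_K+h_K^{-1/2}\|\psi_a\|_{\partial K}\lesssim|\varphi|_{p',\omega_a}.
\]
By H\"older's inequality and \eqref{jack}, $\sum_a|(w,y_a)|\lesssim\|w\|_X|\varphi|_{p',\Omega}$.

\emph{Hypothesis \ref{H5}.} The first inequality follows as in \cite[Corollary 3.4]{CKNS}, with $\rho=1-2^{-1/d}$. Indeed, $\A\sigma_\T$ has no jumps inside the elements of $\T$, a bisection multiplies $h_K$ by $2^{-1/d}$, and replacing $\sigma_\T$ by $\sigma_{\T'}$ changes the estimator on $\T'$ by at most $C\|\sigma_{\T'}-\sigma_\T\|_\A$.

For the second inequality, put $g:=f_{\T'}-f_\T$. Orthogonality gives $\|h_\T g\|^2+\osc(\T')^2\le\osc(\T)^2$. Take $\zeta$ from \eqref{lift}. Then $\ddiv\Pi_{\T'}\zeta=g$, and $\|\Pi_{\T'}\zeta\|\lesssim\|\zeta\|$ by \eqref{Pi1}, since $g\in U_{\T'}$. As $\sigma_{\T'}-\sigma_\T-\Pi_{\T'}\zeta\in Z_{\T'}$,
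\[
|(\A(\sigma-\sigma_{\T'}),\sigma_{\T'}-\sigma_\T)|=|(\A(\sigma-\sigma_{\T'}),\Pi_{\T'}\zeta)|\lesssim\|\sigma-\sigma_{\T'}\|_\A\|h_\T g\| .
\]
Expanding $\|\sigma-\sigma_\T\|_\A^2$ completes the proof.
\end{proof}

\subsection{Conforming elements}
Let $n=1$, let $\A$ be positive definite, and let $u\in H_0^1(\Omega)$ solve $-\ddiv\A\nabla u=f$. Let $u_\T$ be its Galerkin approximation in the space $S_\T\subset H_0^1(\Omega)$ of continuous piecewise polynomials of degree at most $k+1$. We keep the definitions of $\osc$ and $E$, and set $\sigma:=\nabla u$, $\sigma_\T:=\nabla u_\T$, $Z_\T:=\nabla S_\T$ and
\begin{align*}
\mu_\T(K)^2&:=h_K^2\|f+\ddiv\A\sigma_\T\|_K^2+h_K\|[\A\sigma_\T\cdot\nu]\|_{\partial K\cap\Omega}^2,\\
e(K)^2&:=\min_{v\in P_{k+1}}\|\nabla(u-v)\|_K^2+h_K^2\min_{v\in P_k}\|f-v\|_K^2 .
\end{align*}

\begin{thm}\label{conf}
The conforming method satisfies Hypotheses \ref{H1}--\ref{H5}.
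\end{thm}

\begin{proof}
Hypotheses \ref{H1}, \ref{H2} and \ref{H5} follow from the definition of $e$, Galerkin orthogonality, and the standard reliability and estimator reduction \cite{CKNS}.

For Hypothesis \ref{H3} we argue as in \cite{Vee}. Let $v|_K$ be the polynomial that minimizes $\|\nabla(u-v)\|_K$ and has the same mean on $K$ as $u$. The trace and Poincar\'e inequalities bound $h_K^{-1/2}\|[v]\|_F$ by the local errors of the elements adjacent to $F$, for interior and boundary faces alike. Averaging the nodal values of $v$, and setting those on $\partial\Omega$ to zero, gives $v_\T\in S_\T$ with $\|\nabla(u-v_\T)\|_K\lesssim e(\N_1(K))$. Put $\tau_\T:=\nabla v_\T$. By local efficiency \cite{Ver}, the indicator of $\tau_\T$ on $K$ is at most $Ce(\N_2(K))$. By inverse estimates, it differs from $\mu_\T(K)$ by at most $C\delta_K(\A(\sigma_\T-\tau_\T))$.

For Hypothesis \ref{H4}, let $\mathcal E$ be Stein's extension operator from $\R^d\setminus\overline\Omega$ to $\R^d$ \cite[Chapter VI]{Stein}, and put $\chi:=\varphi-\mathcal E(\varphi|_{\R^d\setminus\overline\Omega})$. The map $\varphi\mapsto\chi$ is bounded on all integer order Sobolev spaces on $\R^d$, and by interpolation on $W^{3/2,p}$ and $W^{1/2,p'}$. Moreover, $\chi|_\Omega\in H_0^1(\Omega)$, and $\chi=\varphi$ if $\varphi$ vanishes outside $\Omega$. Let $I_\T$ be the Scott--Zhang projection \cite{SZ} that preserves zero boundary values, and define $R\varphi:=\nabla I_\T\chi$. Then (a) holds with $z_0=0$.

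Since $I_\T$ reproduces affine functions and is locally stable in the $W^{1,p}$-seminorm, we have $\|\nabla I_\T\chi-c_K(\nabla\chi)\|_K\lesssim\delta_K(\nabla\chi)$. So (b) follows from Lemma \ref{Xlem}.

For (c), the term $(w,\nabla\chi)$ is bounded by \eqref{dual}. Elementwise integration by parts gives
\[
|(w,\nabla(\chi-I_\T\chi))|\lesssim\sum_K\delta_K(w)\big(h_K^{-1}\|\chi-I_\T\chi\|_K+h_K^{-1/2}\|\chi-I_\T\chi\|_{\partial K}\big).
\]
The operator $I_\T$ reproduces constants, and its nodal values on $K$ are weighted means over elements and faces in $\omega_K$. By \eqref{trace}, the bracket is therefore at most $C|\chi|_{p',\omega_K}$. H\"older's inequality and \eqref{jack} complete the proof.
\end{proof}

Finally, consider linear elements for the Poisson problem with standard maximum marking, where enough generations of bisection are used to create a node inside each face of each marked element. The indicators of \cite{Li26} are elementwise equivalent to ours. It is proved in \cite[Section 4]{Li26} that $\mu_j(\M_j)^2\lesssim G_j-G_{j+1}$, where $G_j:=\|\nabla(u-u_j)\|^2+\|h_{\T_j}f\|^2$. Since $G_j\lesssim\mu_j^2$, this gives \eqref{summ}. Also, $e(\cP)\to0$ under uniform refinement. By Theorem \ref{max}, this method is instance optimal for every $\vartheta\in(0,1]$ and every $d\ge2$.

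\begin{thebibliography}{99}
\bibitem{BDD} P. Binev, W. Dahmen and R. DeVore, Adaptive finite element methods with convergence rates, Numer. Math. 97 (2004).
\bibitem{BD} P. Binev and R. DeVore, Fast computation in adaptive tree approximation, Numer. Math. 97 (2004).
\bibitem{CFPP} C. Carstensen, M. Feischl, M. Page and D. Praetorius, Axioms of adaptivity, Comput. Math. Appl. 67 (2014).
\bibitem{CGS} C. Carstensen, D. Gallistl and M. Schedensack, Quasi-optimal adaptive pseudostress approximation of the Stokes equations, SIAM J. Numer. Anal. 51 (2013).
\bibitem{CH} C. Carstensen and R. H. W. Hoppe, Error reduction and convergence for an adaptive mixed finite element method, Math. Comp. 75 (2006).
\bibitem{CR} C. Carstensen and H. Rabus, Axioms of adaptivity with separate marking for data resolution, SIAM J. Numer. Anal. 55 (2017).
\bibitem{CKNS} J. M. Casc\'on, C. Kreuzer, R. H. Nochetto and K. G. Siebert, Quasi-optimal convergence rate for an adaptive finite element method, SIAM J. Numer. Anal. 46 (2008).
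\bibitem{CHX} L. Chen, M. Holst and J. Xu, Convergence and optimality of adaptive mixed finite element methods, Math. Comp. 78 (2009).
\bibitem{DGS} L. Diening, L. Gehring and J. Storn, Adaptive mesh refinement for arbitrary initial triangulations, arXiv:2306.02674.
\bibitem{DK} L. Diening and C. Kreuzer, On the threshold condition for D\"orfler marking, Comput. Methods Appl. Math. 21 (2021).
\bibitem{DKS} L. Diening, C. Kreuzer and R. Stevenson, Instance optimality of the adaptive maximum strategy, Found. Comput. Math. 16 (2016).
\bibitem{DS} L. Diening and J. Storn, Optimal AFEM convergence for any bulk parameter smaller than one, arXiv:2610.39719.
\bibitem{EGSV} A. Ern, T. Gudi, I. Smears and M. Vohral\'ik, Equivalence of local- and global-best approximations, a simple stable local commuting projector, and optimal $hp$ approximation estimates in $H(\mathrm{div})$, IMA J. Numer. Anal. 42 (2022).
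\bibitem{GR} V. Girault and P.-A. Raviart, Finite Element Methods for Navier--Stokes Equations, Springer, 1986.
\bibitem{Gri} P. Grisvard, Elliptic Problems in Nonsmooth Domains, Pitman, 1985.
\bibitem{HX} R. Hiptmair and J. Xu, Nodal auxiliary space preconditioning in $H(\mathrm{curl})$ and $H(\mathrm{div})$ spaces, SIAM J. Numer. Anal. 45 (2007).
\bibitem{HLMS} M. Holst, Y. Li, A. Mihalik and R. Szypowski, Convergence and optimality of adaptive methods for Poisson's equation in the FEEC framework, arXiv:1306.1886.
\bibitem{HY} J. Hu and G. Yu, A unified analysis of quasi-optimal convergence for adaptive mixed finite element methods, SIAM J. Numer. Anal. 56 (2018); arXiv:1601.00132.
\bibitem{HuangXu} J. Huang and Y. Xu, Convergence and complexity of arbitrary order adaptive mixed element methods for the Poisson equation, Sci. China Math. 55 (2012).
\bibitem{IP} M. Innerberger and D. Praetorius, Instance-optimal goal-oriented adaptivity, arXiv:1907.13035.
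\bibitem{KS} C. Kreuzer and M. Schedensack, Instance optimal Crouzeix--Raviart adaptive finite element methods for the Poisson and Stokes problems, IMA J. Numer. Anal. 36 (2016).
\bibitem{Li21} Y. Li, Quasi-optimal adaptive mixed finite element methods for controlling natural norm errors, Math. Comp. 90 (2021).
\bibitem{Li26} Y. Li, Rate optimality of AFEM with maximum marking, arXiv:2611.03387.
\bibitem{Nep} S. V. Nepomnyaschikh, Mesh theorems on traces, normalizations of function traces and their inversion, Soviet J. Numer. Anal. Math. Modelling 6 (1991).
\bibitem{SZ} L. R. Scott and S. Zhang, Finite element interpolation of nonsmooth functions satisfying boundary conditions, Math. Comp. 54 (1990).
\bibitem{Stein} E. M. Stein, Singular Integrals and Differentiability Properties of Functions, Princeton University Press, 1970.
\bibitem{Ste07} R. Stevenson, Optimality of a standard adaptive finite element method, Found. Comput. Math. 7 (2007).
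\bibitem{Ste08} R. Stevenson, The completion of locally refined simplicial partitions created by bisection, Math. Comp. 77 (2008).
\bibitem{Tri} H. Triebel, Theory of Function Spaces, Birkh\"auser, 1983.
\bibitem{Vee} A. Veeser, Approximating gradients with continuous piecewise polynomial functions, Found. Comput. Math. 16 (2016).
\bibitem{Ver} R. Verf\"urth, A Posteriori Error Estimation Techniques for Finite Element Methods, Oxford University Press, 2013.
\end{thebibliography}

\end{document}
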